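\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{cor*}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{Positively curved Euclidean submanifolds\\ in high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sphere theorem for positively curved Euclidean submanifolds whose codimension may grow linearly with the dimension, and whose pinching may tend to zero. If a compact $M^n\subset\R^{n+p}$ is pointwise $\delta$-pinched with $\delta n\ge 32(p+1)$, then its universal cover is homeomorphic to a sphere, and so is $M^n$ itself when $n$ is even. The linear order of the codimension is optimal. For nonnegative curvature we obtain a connectivity theorem which is asymptotically sharp for products of spheres. Both results come from an index estimate for harmonic two-spheres, which also gives an intrinsic sphere theorem in terms of the trace norm of the curvature.
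\end{abstract}
\maketitle

A compact positively curved Euclidean submanifold of dimension at least three is a sphere if its codimension is one or two. In codimension two this rests on the observation of A. Weinstein \cite{We} that the curvature operator is positive, on the Morse theory of J. D. Moore \cite{Mo1}, and on the Ricci flow \cite{BW}. L. Florit and W. Ziller \cite{FZ} carried the theory over to nonnegative curvature, where products of two convex hypersurfaces enter the list.

Much less is known beyond codimension two. Moore \cite{Mo2} showed that a compact $M^n\subset\R^{2n-1}$ of constant positive curvature is simply connected. There are also many sphere theorems in arbitrary codimension, e.g.\ \cite{LS,AB,GX,Vl}, but their hypotheses involve the second fundamental form or the mean curvature. We show here that a weak intrinsic hypothesis suffices, in a range of codimensions proportional to the dimension.

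All manifolds are connected. Denote by $K_{\min}(x)$ and $K_{\max}(x)$ the extreme values of the sectional curvature at $x\in M$. We call $M$ {\it pointwise $\delta$-pinched} if $K_{\min}\ge\delta K_{\max}>0$ at every point.

\begin{main}\label{A}
Let $f\colon M^n\to\R^{n+p}$ be an isometric immersion of a compact pointwise $\delta$-pinched manifold, and assume that
$$
\delta\, n\ge 32\,(p+1).
$$
Then the universal cover of $M^n$ is homeomorphic to $\Sph^n$, and $\pi_1(M^n)$ has odd order. If $n$ is even, $M^n$ itself is homeomorphic to $\Sph^n$.
\end{main}

Without the immersion, the classification theorems require $\delta$ to be above or very close to $1/4$; see \cite{MM,BS,PT}. In Theorem~\ref{A} the pinching may decay like $1/n$. For instance, $\delta=128/n$ is enough in codimension three. No bound is imposed on the second fundamental form, which can be made arbitrarily large by composing $f$ with a flat hypersurface.

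The first example shows that one cannot argue as in codimension two, by reducing to a stronger curvature condition at each point.

\medskip
{\it Example 1: Pinched curvature with a negative isotropic curvature.}
\medskip

The Veronese embedding realizes $\CP^2$, with curvatures in $[1,4]$, in a $7$-sphere of curvature $3$. Let $\alpha_0\colon\R^4\times\R^4\to\R^3$ be its second fundamental form in that sphere, and let $\pi\colon\R^n\to\R^4$ be the orthogonal projection. Consider
$$
\alpha(X,Y)=\big(\sqrt{5/2}\,\la X,Y\ra,\ \alpha_0(\pi X,\pi Y)\big)\in\R^4,
$$
which is the second fundamental form at the origin of a quadratic graph in $\R^{n+4}$. By the Gauss equation its sectional curvatures lie in $[1/2,7/2]$. On $\R^4$ its curvature tensor is that of $\CP^2$ minus the tensor of constant curvature $1/2$. Since $\CP^2$ has vanishing isotropic curvatures, $\alpha$ has negative ones. Thus the pointwise hypotheses of Theorem~\ref{A} do not imply nonnegative isotropic curvature, however large $n$ is.

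\medskip
{\it Example 2: A pinched $\CP^m$ in linear codimension.}
\medskip

For every $\delta<1/4$ there is a constant $C$ such that, for all $m$, $\CP^m$ embeds in $\R^{Cm}$ with $\delta$-pinched curvature. Hence no bound of higher order in $n$ can be allowed for $p$ in Theorem~\ref{A}.

To see this, start with the Veronese embedding $\iota([z])=zz^*$, $|z|=1$, into the Hermitian matrices with norm $|B|^2=\frac12\tr B^2$. It has curvatures in $[1,4]$. Its tangent vectors $zw^*+wz^*$ have rank at most $2$, and the values
$$
\alpha(w,w')=ww'^*+w'w^*-2\,\mathrm{Re}\la w,w'\ra\,zz^*
$$
of its second fundamental form have rank at most $3$ and norm at most $2|w||w'|$. Given $\e>0$, the restricted isometry theorem of Cand\`es and Plan \cite[Theorem 2.3]{CP}, applied to the underlying real matrices, provides a linear map $L$ into $\R^{C(\e)m}$ with
$$
\big|\,|LB|^2-|B|^2\big|\le\e|B|^2\quad\text{for all $B$ of rank at most $6$}.
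$$
By polarization, $|\la LB,LB'\ra-\la B,B'\ra|\le\e|B||B'|$ if $B,B'$ have rank at most $3$. So $L\circ\iota$ is an embedding. Its second fundamental form is the normal part of $L\alpha$, and the tangential part of $L\alpha$ is $O(\e)$. By the Gauss equation the sectional curvatures change by $O(\e)$, uniformly in $m$.

\medskip

For nonnegative curvature the conclusion has to leave room for products of spheres. Given a unit vector $X$, let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of the Jacobi operator $J_X=R(\cdot,X)X$. For $0<\delta\le1$ set
$$
r_\delta(X)=\sum_{j=1}^n\min\Big\{1,\frac{\lambda_j}{\delta K_{\max}}\Big\}.
$$
If the curvature is nonnegative, $r_\delta(X)$ is at least the number of eigenvalues $\lambda_j\ge\delta K_{\max}$, while $r_1(X)=\Ric(X,X)/K_{\max}$.

\begin{main}\label{B}
Let $f\colon M^n\to\R^{n+p}$ be an isometric immersion of a compact manifold with nonnegative sectional curvature and no flat points. If $r_\delta(X)\ge r$ for all unit vectors $X$, then
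$$
\pi_k(M^n)=0\quad\text{for}\quad 2\le k\le r-4\sqrt{(p+1)\,n/\delta}.
$$
\end{main}

A product of $p$ unit spheres $\Sph^m$ has codimension $p$, $r_1=m-1$ and $\pi_m\ne0$. So for each $p$ the leading term is sharp as $n\to\infty$. In the same way, $\Sph^m\times\Sph^m$ shows that the term $n/2$ below cannot be lowered.

\begin{cor*}
Let $M^n$ be a compact manifold with nonnegative sectional curvature, isometrically immersed in $\R^{n+p}$. If
$$
\Ric\ge\Big(\frac n2+4\sqrt{(p+1)n}\Big)K_{\max}>0
$$
at every point, then the universal cover of $M^n$ is homeomorphic to $\Sph^n$.
\end{cor*}

Apart from the claims about $\pi_1$, the immersion is used only through one fact: the endomorphisms $R(X,Y)$ have rank at most $2p$. This controls their {\it trace norm} $\|R(X,Y)\|_1$, the sum of their singular values, and leads to an intrinsic statement.

\begin{main}\label{C}
Let $M^n$ be a compact Riemannian manifold such that, at every point and for all orthonormal $X,Y$,
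$$
\|R(X,Y)\|_1<\frac{n}{24}\,K_{\min}.
$$
Then the universal cover of $M^n$ is homeomorphic to $\Sph^n$.
\end{main}

Quarter pinching enters the theorem of Micallef and Moore \cite{MM} by bounding every mixed component $R_{1234}$ in terms of $K_{\min}$. Theorem~\ref{C} only asks that the {\it average} singular value of $R(X,Y)$ be small. Individual ones may have order $nK_{\min}$, and the same is true of $K_{\max}$. The order $n$ is optimal, since on $\CP^{n/2}$ the largest trace norm is $(2n+4)K_{\min}$.

Our results concern high dimensions, and we have not tried to optimize the constants. They leave open whether the pinching in Theorem~\ref{A} can be dropped when $n$ is large compared with $p$, whether a nontrivial group of odd order can occur, and whether the sphere is always standard.

\medskip

The proofs follow the strategy of \cite{MM}: we show that every nonconstant harmonic two-sphere has large Morse index. In \cite{MM}, and in its refinements \cite{MR,CW}, the test sections are holomorphic and the curvature term has a sign. By Example~1 we have no such sign. Instead, we take a holomorphic frame $G$ over a disc and test with the columns of
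$$
W=2G\,(I+G^*G)^{-1}.
$$
This is a contraction, and it is twice a block of the orthogonal projection onto the graph of $G$. The Chern--Weil formula for a holomorphic subbundle, in the form familiar from Uhlenbeck and Yau \cite{UY}, bounds the energy of this projection linearly in the trace norm of the curvature, with constants independent of the rank. It follows that most columns of $W$ are almost parallel and of almost unit length. The discs are superlevel sets of a logarithmic potential, and we average over the level. Such potentials have long been used for the magnetic Laplacian, that is, for line bundles; see e.g.\ \cite{FH,CLPS}.

\section{Preliminaries}

For a linear map $B$ we write $|B|$ for the Hilbert--Schmidt norm and $\|B\|_1$ for the trace norm. If $B$ is self-adjoint, $B_+$ is its positive part. We begin with the consequence of low codimension that we need.

\begin{lem}\label{rank}
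If $M^n$ has nonnegative sectional curvature and is isometrically immersed in $\R^{n+p}$, then for all orthonormal $X,Y$,
$$
\|R(X,Y)\|_1\le\Big(\frac43\,p+1\Big)K_{\max}.
$$
\end{lem}

\begin{proof}
We may assume that $K_{\max}=1$ at the given point. Write $R=\frac12R_1+S$, where $R_1$ is the tensor of constant curvature one. We first recall Karcher's proof \cite{Ka} of Berger's inequality. The sectional curvatures of $S$ lie in $[-\frac12,\frac12]$, so $S(\cdot,Z)Z$ has operator norm at most $\frac12|Z|^2$. Polarizing, we get $|S(X,Y)Z+S(X,Z)Y|\le1$ for unit vectors $X,Y,Z$. By the Bianchi identity,
$$
3S(X,Y)Z=\big(S(X,Y)Z+S(X,Z)Y\big)-\big(S(Y,X)Z+S(Y,Z)X\big).
$$
Hence $S(X,Y)$ has operator norm at most $2/3$.

Let $A_1,\dots,A_p$ be the shape operators of an orthonormal normal frame. By the Gauss equation, the image of $R(X,Y)$ lies in the span of the vectors $A_aX$ and $A_aY$. If $\Pi$ is the orthogonal projection onto this span, whose dimension is at most $2p$, then
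$$
\|R(X,Y)\|_1\le\|\Pi S(X,Y)\|_1+\tfrac12\|R_1(X,Y)\|_1\le\tfrac23\cdot 2p+1.\qedhere
$$
\end{proof}

Let $u\colon\Sph^2=\C\cup\{\infty\}\to M^n$ be harmonic. Then $u$ is smooth and weakly conformal. In the coordinate $z=x+iy$, the bundle $u^*TM$ has curvature $F=[\nabla_x,\nabla_y]=R(u_x,u_y)$, and the second variation of the energy is
\begin{equation}\label{index}
Q(V)=\int_\C|\nabla V|^2-\la\mathcal KV,V\ra,\qquad \mathcal K=J_{u_x}+J_{u_y}.
\end{equation}
Integrals over subsets of $\C$ are taken with respect to $dx\,dy$, and $\Delta=\partial_x^2+\partial_y^2$. We extend $Q$ to a Hermitian form on the sections of $E=u^*TM\otimes\C$. The Morse index $\ind(u)$ is the largest complex dimension of a space of Lipschitz sections on which $Q$ is negative definite. Its link with topology is the following result of Micallef and Moore \cite{MM}.

\begin{prop}\label{exist}
If $M$ is a compact Riemannian manifold and $\pi_k(M)\ne0$ for some $k\ge2$, then there is a nonconstant harmonic map $u\colon\Sph^2\to M$ with $\ind(u)\le k-2$.
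\end{prop}

We also use the following known fact; compare Donaldson \cite{Do}. Here $\nabla_z=\frac12(\nabla_x-i\nabla_y)$ and $\nabla_{\bar z}=\frac12(\nabla_x+i\nabla_y)$, and a frame is viewed as a bundle isomorphism from the trivial bundle $\C^n$.

\begin{prop}\label{frame}
Let $D\subset\C$ be a closed topological disc with smooth boundary. Then $E|_D$ has a smooth frame $G$ such that $\nabla_{\bar z}G=0$ on $D$ and $G^*G=I$ on $\partial D$.
\end{prop}

\begin{proof}
The operator $\nabla_{\bar z}$ makes $E$ a holomorphic bundle, which over $\C$ has a holomorphic frame $G_0$. Identify $D$ with the unit disc by a conformal map, which is smooth up to the boundary. In a smooth unitary frame, $G_0|_{\partial D}$ is a smooth loop in $GL_n(\C)$. By \cite[Theorem 8.1.1]{PS}, every such loop is a product $\gamma_u\gamma_+$, where $\gamma_u$ is a unitary loop and $\gamma_+$ extends to a smooth map $D\to GL_n(\C)$ holomorphic in the interior. Take $G=G_0\gamma_+^{-1}$.
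\end{proof}

\section{Instability of harmonic spheres}

The purpose of this section is to prove the index estimate from which the other theorems follow.

\begin{main}\label{D}
Let $M^n$ be a Riemannian manifold, $\kappa>0$ a continuous function on $M^n$, and $\ell,\Lambda\ge0$ constants. Assume that, for all orthonormal $X,Y$,
$$
\tr(\kappa I-J_X)_+\le\ell\,\kappa\qquad\text{and}\qquad\|R(X,Y)\|_1\le\Lambda\,\kappa.
$$
Then every nonconstant harmonic map $u\colon\Sph^2\to M^n$ satisfies
$$
(1-\theta)\big(n-\ind(u)\big)\le\ell+\frac{3\Lambda}{\theta}\qquad\text{for all }\ 0<\theta<1.
$$
\end{main}

The key step is the construction of almost parallel sections over a disc.

\begin{lem}\label{key}
Let $D$ be as in Proposition~\ref{frame}, and let $\tau\ge0$ be a smooth function on $D$ with $\tau|_{\partial D}=0$ and $\rho:=-\Delta\tau\ge0$. Then there is a smooth bundle map $W\colon D\times\C^n\to E|_D$ such that $W^*W\le I$ and
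\begin{equation}\label{energy}
\int_D\tau|\nabla W|^2+\rho\,(n-|W|^2)\ \le\ 2\int_D\tau\|F\|_1.
\end{equation}
\end{lem}

\begin{proof}
Consider first a Hermitian bundle $\mathcal E\to D$ with a unitary connection of curvature $\mathcal F=[\nabla_x,\nabla_y]$, and an injective bundle map $S\colon D\times\C^n\to\mathcal E$ with $\nabla_{\bar z}S=0$. Set $H=S^*S$ and $S_z=\nabla_zS$, and let $P=SH^{-1}S^*$ be the orthogonal projection onto the image of $S$. Since $\partial_zH=S^*S_z$, we have
$$
\partial_z\log\det H=\tr(H^{-1}S^*S_z),\qquad \nabla_zP=(I-P)S_zH^{-1}S^*.
$$
Moreover, $\nabla_{\bar z}S_z=[\nabla_{\bar z},\nabla_z]S=-\frac i2\mathcal FS$. Therefore
\begin{align*}
\partial_{\bar z}\partial_z\log\det H
&=\tr\big(H^{-1}S_z^*(I-P)S_z\big)-\tfrac12\tr(i\mathcal FP)\\
&=|\nabla_zP|^2-\tfrac12\tr(i\mathcal FP).
\end{align*}
As $P$ is self-adjoint, $|\nabla P|^2=4|\nabla_zP|^2$, and we arrive at the Chern--Weil formula
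\begin{equation}\label{cw}
\Delta\log\det S^*S=|\nabla P|^2-2\tr(i\mathcal FP).
\end{equation}

Now let $G$ be the frame of Proposition~\ref{frame}, and put $h=G^*G$. Since $F$ is real and skew-symmetric, $\tr F=0$. Thus \eqref{cw}, applied to $S=G$ and $\mathcal E=E$, says that $\log\det h$ is harmonic. It vanishes on $\partial D$, so $\det h\equiv1$. Writing the eigenvalues of $h$ as $e^{2s_j}$, we have $\sum s_j=0$, and hence
$$
\phi:=\log\det\frac{I+h}{2}=\sum_j\log\cosh s_j.
$$
This function is smooth and vanishes on $\partial D$.

Next, apply \eqref{cw} to the graph map $S=(I,G)$ into $\mathcal E=\C^n\oplus E$, with the trivial connection on the first summand. Here $H=I+h$ and
$$
P=\begin{pmatrix}H^{-1}&H^{-1}G^*\\ GH^{-1}&P_E\end{pmatrix},\qquad P_E=GH^{-1}G^*.
$$
Define $W=2GH^{-1}$. The two off-diagonal blocks give $|\nabla P|^2\ge\frac12|\nabla W|^2$. Since $0\le P_E\le I$ and $\tr F=0$,
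$$
2\tr(i\mathcal FP)=\tr\big(iF(2P_E-I)\big)\le\|F\|_1.
$$
We conclude that
\begin{equation}\label{subharm}
\Delta\phi\ge\tfrac12|\nabla W|^2-\|F\|_1.
\end{equation}

The eigenvalues of $W^*W=4h(I+h)^{-2}$ are $(\cosh s_j)^{-2}$. So $W^*W\le I$, and the inequality $1-c\le-\log c$ gives $n-|W|^2\le2\phi$. Finally, $\int_D\tau\Delta\phi=-\int_D\rho\phi$, because $\tau$ and $\phi$ vanish on $\partial D$. Multiplying \eqref{subharm} by $2\tau$ and integrating yields \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
We may assume that $\kappa$ is smooth. Indeed, a smooth function between $(1-\e)\kappa$ and $\kappa$ satisfies the hypotheses with $\ell$ and $\Lambda$ divided by $1-\e$, and we can let $\e\to0$. We may also assume that $d:=n-\ind(u)$ is positive. Fix $0<\theta<1$.

Set $\rho=2\,(\kappa\circ u)\,|u_x|^2$. Then $\rho\,dx\,dy$ is a smooth nonnegative $2$-form on $\Sph^2$ which is not identically zero. Where $du\ne0$, the vectors $X=u_x/|u_x|$ and $Y=u_y/|u_x|$ are orthonormal, and we put
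$$
N=|u_x|^2\big((\kappa I-J_X)_++(\kappa I-J_Y)_+\big).
$$
Elsewhere we put $N=0$. The hypotheses give
\begin{equation}\label{hyp}
\mathcal K\ge\rho I-N,\qquad N\ge0,\qquad \tr N\le\ell\rho,\qquad 2\|F\|_1\le\Lambda\rho.
\end{equation}

Since $\rho=O(|z|^{-4})$, the logarithmic potential
$$
t(z)=-\frac1{2\pi}\int_\C\log|z-w|\,\rho(w)
$$
is a smooth function with $-\Delta t=\rho$. It tends to $-\infty$ at infinity, because $\int_\C\rho>0$. Let $a<\max t$ be a regular value. Then $D_a=\{t\ge a\}$ is compact with smooth boundary. Each of its components is a disc, since a hole would contradict the minimum principle for the superharmonic function $t$. Applying Lemma~\ref{key} on each component to $\tau=t-a$, we obtain a bundle map $W$ over $D_a$.

On $D_a$ consider the cutoff function $\eta=1-e^{-\theta\tau}$. It vanishes on $\partial D_a$ and satisfies
$$
0\le\eta\le1,\qquad\eta^2\le\tau,\qquad
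\Delta\eta=-\theta e^{-\theta\tau}\big(\rho+\theta|\nabla\tau|^2\big)\le0.
$$
For $v\in\C^n$, the section $\eta Wv$, extended by zero, is Lipschitz on $\Sph^2$. Integrating by parts and using $|Wv|\le|v|$, we get
\begin{align*}
\int|\nabla(\eta Wv)|^2&=\int\eta^2|\nabla(Wv)|^2-\eta\,\Delta\eta\,|Wv|^2\\
&\le\int\tau|\nabla(Wv)|^2+|v|^2\int|\nabla\eta|^2,
\end{align*}
all integrals being over $D_a$. On the other hand, by \eqref{hyp},
$$
\eta^2\la\mathcal KWv,Wv\ra\ge\rho\eta^2|v|^2-\rho\big(|v|^2-|Wv|^2\big)-\eta^2\la NWv,Wv\ra.
$$
Inserting these in \eqref{index} gives
\begin{equation}\label{test}
Q(\eta Wv)\le-m|v|^2+B(v),\qquad m=\int\rho\eta^2-|\nabla\eta|^2,
\end{equation}
where
$$
B(v)=\int\tau|\nabla(Wv)|^2+\rho\big(|v|^2-|Wv|^2\big)+\eta^2\la NWv,Wv\ra
$$
is a nonnegative Hermitian form on $\C^n$. By \eqref{energy} and \eqref{hyp},
$$
\tr B\le\Lambda\int\rho\tau+\ell\int\rho\eta^2.
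$$

According to \eqref{test}, $Q(\eta Wv)<0$ for every $v\ne0$ in the sum of the eigenspaces of $B$ with eigenvalue less than $m$. That sum therefore has dimension at most $\ind(u)$. So at least $d$ eigenvalues of $B$ are $\ge m$, and as the others are nonnegative, $dm\le\tr B$. Another integration by parts gives
$$
\int|\nabla\eta|^2=\frac\theta2\int\big\la\nabla(1-e^{-2\theta\tau}),\nabla\tau\big\ra=\frac\theta2\int\rho\,(1-e^{-2\theta\tau}).
$$
Thus $dm\le\tr B$ implies
\begin{equation}\label{level}
\int_{\{t\ge a\}}\rho\;g(t-a)\le0,
\end{equation}
where
$$
g(s)=(d-\ell)(1-e^{-\theta s})^2-\frac{d\theta}{2}(1-e^{-2\theta s})-\Lambda s.
$$

By Sard's theorem, \eqref{level} holds for almost every $a\in\R$. We multiply it by $\theta e^{\theta a}$ and integrate over $a$. Since $t$ is bounded above and $g$ grows at most linearly, Fubini's theorem applies and gives
$$
\Big(\int_\C\rho\,e^{\theta t}\Big)\int_0^\infty\theta e^{-\theta s}g(s)\,ds\le0.
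$$
The first factor is positive. The substitution $c=e^{-\theta s}$ shows that the second one equals
$$
\frac{d-\ell}{3}-\frac{d\theta}{3}-\frac\Lambda\theta.
$$
Hence $(1-\theta)d\le\ell+3\Lambda/\theta$.
\end{proof}

\section{Pinched and nonnegatively curved immersions}

We now turn the index estimate into topology. Recall that a compact simply connected $n$-manifold with $\pi_k=0$ for $2\le k\le n/2$ is a homotopy sphere, by the Hurewicz theorem and Poincar\'e duality. For $n\ge5$ it is then homeomorphic to $\Sph^n$ by \cite{Sm}.

\begin{proof}[Proof of Theorem~\ref{C}]
The hypothesis forces $K_{\min}>0$, so the universal cover is compact. It also forces $n>48$, since $\|R(X,Y)\|_1\ge2K_{\min}$.

Take $\kappa=K_{\min}$ in Theorem~\ref{D}. We have $J_X\ge\kappa I$ on $X^\perp$ and $J_XX=0$, so we can use $\ell=1$. By compactness we can use some $\Lambda<n/24$. With $\theta=1/2$, every nonconstant harmonic sphere satisfies
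$$
\ind(u)\ge n-2-12\Lambda>\frac n2-2.
$$
By Proposition~\ref{exist}, $\pi_k(M^n)=0$ for $2\le k\le n/2$.
\end{proof}

For the fundamental group we use Atiyah's method \cite{At2} for proving nonimmersion theorems.

\begin{lem}\label{rp}
If a closed manifold homotopy equivalent to $\RP^n$ immerses in $\R^{n+p}$, then $2^{(n-1)/2}\le2^p(n+p+1)$.
\end{lem}

\begin{proof}
By \cite{Ad1}, $\widetilde{KO}(\RP^n)$ is cyclic of order $2^\varphi$, where $\varphi\ge(n-1)/2$ is the number of integers in $[1,n]$ congruent to $0,1,2$ or $4$ mod $8$. It is generated by $x=L-1$, with $L$ the tautological line bundle, and $x^2=-2x$. By \cite{Ad2}, its elements are determined by their stable fiber homotopy types.

Let $\nu$ be the normal bundle of the immersion, pulled back to $\RP^n$ by a homotopy equivalence. The stable fiber homotopy type of the tangent bundle of a closed manifold is a homotopy invariant \cite{At1}. Hence $\nu-p=-(n+1)x$, as for $\RP^n$ itself.

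Since $\nu$ has rank $p$, the series $\gamma_t(\nu-p)=(1+tx)^{-(n+1)}$ of its $\gamma$-operations has degree at most $p$ in $t$; see \cite{At2}. The coefficient of $t^{p+1}$ is $-2^p\binom{n+p+1}{p+1}x$, so $2^\varphi$ divides $2^p\binom{n+p+1}{p+1}$. The claim follows, because a power of $2$ dividing a binomial coefficient $\binom{j}{i}$ is at most $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{rank}, for orthonormal $X,Y$ we have
$$
\|R(X,Y)\|_1<\frac{4(p+1)}{3\delta}\,K_{\min}\le\frac n{24}\,K_{\min}.
$$
So Theorem~\ref{C} shows that the universal cover $\tilde M^n$ is homeomorphic to $\Sph^n$.

Suppose that $\pi_1(M^n)$ has even order. Then $M^n$ is covered by the quotient of $\tilde M^n$ by a free involution. This quotient immerses in $\R^{n+p}$ and, like every quotient of a homotopy sphere by a free involution, is homotopy equivalent to $\RP^n$; see \cite{LM}. Since $p+1\le n/32$, Lemma~\ref{rp} gives
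$$
\frac{n-1}2\le\frac n{32}+\log_2(2n).
$$
This is false for all $n\ge32$, and hence the order is odd. If $n$ is even, the order also divides $\chi(\tilde M^n)=2$, so $M^n$ is simply connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $\kappa=\delta K_{\max}$, which is positive since there are no flat points. Then $\tr(\kappa I-J_X)_+=(n-r_\delta(X))\,\kappa$. By Lemma~\ref{rank}, Theorem~\ref{D} applies with
$$
\ell=n-r,\qquad\Lambda=\frac{4(p+1)}{3\delta}.
$$
Put $\theta=\sqrt{3\Lambda/n}$, so that $2\theta n=4\sqrt{(p+1)n/\delta}$. If $\theta\ge1$, the asserted range of $k$ is empty. Otherwise, every nonconstant harmonic sphere satisfies
$$
n-\ind(u)\le\ell+\theta n+\frac{3\Lambda}\theta=n-r+4\sqrt{(p+1)n/\delta}.
$$
Thus $\ind(u)\ge r-4\sqrt{(p+1)n/\delta}$, and Proposition~\ref{exist} completes the proof.
\end{proof}

The Corollary is the case $\delta=1$. Its hypothesis forces $n\ge5$, the universal cover is compact by Myers' theorem, and Theorem~\ref{B} gives $\pi_k(M^n)=0$ for $2\le k\le n/2$.

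\end{document}
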